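\documentclass[a4paper,12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\newtheorem{theoremenv}{Theorem}
\newtheorem{propositionenv}[theoremenv]{Proposition}
\newtheorem{lemmaenv}[theoremenv]{Lemma}
\newtheorem{corollaryenv}[theoremenv]{Corollary}
\newtheorem{questionenv}[theoremenv]{Question}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\done}{\hfill$\square$\par\bigskip}
\newcommand{\para}{\par\bigskip\noindent}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\col}{\operatorname{col}}
\begin{document}

\begin{center}
\Large Schur Numbers Grow Superexponentially
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent The \textit{Schur number} $S(k)$ is the largest $N$ for which $\{1,\dots,N\}$ is a union of $k$ sum-free sets. We prove that $S(k)\geq \exp(ck\sqrt{\log k})$ for an absolute constant $c>0$ and all large $k$. This gives a negative answer to Erd\H{o}s's question of whether $S(k)$ grows only exponentially.
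\end{abstract}

\noindent\textbf{1. Introduction.} A set in an abelian group is \textit{sum-free} when it contains no solution of $x+y=z$, the case $x=y$ included. Green \cite{Green} and Sapozhenko \cite{Sap} proved the conjecture of Cameron and Erd\H{o}s that $[N]=\{1,\dots,N\}$ has $O(2^{N/2})$ sum-free subsets, and their work shows that almost all of these have one of two simple shapes. Much less is known about how several sum-free sets can fit together. The basic problem is the oldest in the subject: how many of them are needed to cover $[N]$? Let $S(k)$ be the largest $N$ for which $k$ are enough. In 1916 Schur \cite{Schur} proved that
\begin{equation}\label{schur}
\tfrac12(3^k-1)\;\leq\; S(k)\;<\; e\,k!.
\end{equation}
Erd\H{o}s asked whether the lower bound is of the right kind (see \cite{Bloom}).
\begin{questionenv}[Erd\H{o}s]\label{q}
Is there a constant $C$ such that $S(k)\leq C^k$ for all $k$?
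\end{questionenv}
The upper bound in \eqref{schur} has been improved only by a constant factor. The base $3$ in the lower bound has been raised several times, by Abbott and Hanson \cite{AH} and Rowley \cite{Row} among others. The best published value is $380^{1/5}=3.28\ldots$, due to Ageron, Casteras, Pellerin, Portella, Rimmel and Tomasik \cite{Ag}; see \cite{Ben} for recent work in this direction.
\para
Colouring the edge $xy$ according to $|x-y|$ shows that $S(k)+2\leq R_k(3)$, where $R_k(3)$ is the $k$-colour Ramsey number of the triangle. The analogue of Question \ref{q} for $R_k(3)$ was settled in 2026 by OpenAI \cite{OAI}, who proved that
\[ R_k(3)\;\geq\; k^{(1/3-o(1))k}.\]
That construction uses different sets of colours on different parts of the vertex set. It is not translation-invariant, and it gives no lower bound for $S(k)$.
\para
Our main result answers Question \ref{q}.
\begin{theoremenv}\label{main}
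For all sufficiently large $k$ we have
\[ S(k)\;\geq\;\exp\Big(\tfrac{1}{2000}\,k\sqrt{\log k}\Big).\]
Indeed there is an integer $m$, with $m-1$ at least this large, such that the integers not divisible by $m$ form a union of $k$ sum-free sets.
\end{theoremenv}
Thus the $k$-colour version of the Cameron--Erd\H{o}s count, the number of subsets of $[N]$ which are unions of $k$ sum-free sets, is at least $2^{(1-\delta_k)N}$ with $\delta_k$ superexponentially small.
\para
The problem makes sense in any finite abelian group $G$. Write $s(G)$ for the least number of sum-free sets whose union is $G\setminus\{0\}$. Even for $G=\F_2^n$, where $s(G)$ is the chromatic number of a projective space, the known upper bounds are linear in $\log|G|$: Bishnoi, Cames van Batenburg and Ravi \cite{BCR} showed that $s(\F_2^n)\leq \lfloor 2n/3\rfloor+1$. We obtain a sublinear bound for every group.
\begin{theoremenv}\label{groups}
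Every abelian group $G$ of order $N\geq 3$ satisfies
\[ s(G)\;=\;O\Big(\frac{\log N}{\sqrt{\log\log N}}\Big),\]
with an absolute implied constant. In particular $s(\F_2^n)=O(n/\sqrt{\log n})$.
\end{theoremenv}
Erd\H{o}s \cite{Erd} showed that any $N$ nonzero integers include a sum-free set of size at least $N/3$, so that they can be covered by $O(\log N)$ sum-free sets. This too can be improved.
\begin{corollaryenv}\label{sets}
Every set of $N\geq 3$ nonzero integers is a union of $O(\log N/\sqrt{\log\log N})$ sum-free sets.
\end{corollaryenv}

\bigskip
\noindent\textbf{2. A strategy for covering by sum-free sets.} All three results will be deduced in \S 5 from the following statement about vector spaces. The obvious bound for $s(\F_q^n)$ is $O(n\log q)$, and the point is that the factor $\log q$ disappears when $n$ is large.
\begin{propositionenv}\label{vector}
If $q$ is a sufficiently large prime power and $n\geq\exp(70\log^2 q)$, then $s(\F_q^n)\leq 204n$.
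\end{propositionenv}
We think of the sum-free sets as colours, and of a vector as a rectangular array whose entries lie in a smaller space $V$. The argument has two parts.
\para
Part I. We use $O(\dim V)$ pseudorandom colours on $V$. They leave uncovered a set $Y$ which may be large, but which contains no large difference set $X-X$. This allows us to construct a small family of \textit{frames}. A frame is a list of subsets of $V$, called cells, such that the difference of two elements from different cells never lies in $Y$. If one cell is deleted from each frame then very little of $V$ remains, however the cells are chosen.
\para
Part II. We colour the arrays all of whose entries lie in $Y$, making each colour serve in about $\log q$ different places. A colour used in several places is at risk from pairs of vectors which differ in a short string, their \textit{signature}. There are two ways to remove the risk. A \textit{row colour} accepts every signature, but requires a certain entry of the array to lie in the cell indexed by that signature. The difference of a dangerous pair then has an entry outside $Y$. A \textit{column colour} accepts just one prescribed signature. Neither kind would be enough alone. However, the row colours reduce the possibilities for the relevant column to a short list, and signatures can be prescribed so that the column colours cover this list.
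\para
The idea of reusing colours by guessing labels comes from \cite{OAI}. The division of labour in Part II, with one team producing a short list and another finishing it off, is the one used in hat guessing on complete bipartite graphs \cite{BHKL,ABST}. The new ingredient is the set $Y$, together with its frames, which allows such a strategy to be carried out in a translation-invariant way.
\para
Throughout \S\S 3 and 4, $q$ is a sufficiently large power of a prime $p$, and
\[ h=\lceil\log q\rceil,\qquad a=q^{13},\qquad V=\F_q^{a},\qquad \Sigma=\{0,1\}^{2h}.\]
Logarithms are natural, so $|\Sigma|=4^h\leq q^2$. A \textit{character} is an additive homomorphism to $\R/\Z$. We often use the fact that the preimage of a sum-free set under a homomorphism is sum-free. We also use Hoeffding's inequality: a sum of $r$ independent random variables, each confined to an interval of length $L$, falls short of its mean by $t$ or more with probability at most $\exp(-2t^2/(rL^2))$.

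\para
\textbf{3. Construction of $Y$. Frames.} The following proposition is the only result of this section that is used later.
\begin{propositionenv}\label{frames}
There are a set $Y\subseteq V$ and a family $\mathcal{F}$ of at most $q^{66h}$ frames, each frame $E\in\mathcal{F}$ being a list $(E(\sigma))_{\sigma\in\Sigma}$ of possibly empty subsets of $V$, such that the following hold.\\
\emph{(i)} $V\setminus Y$ is a union of $2a$ sum-free sets.\\
\emph{(ii)} If $E\in\mathcal{F}$, $x\in E(\sigma)$, $x'\in E(\sigma')$ and $\sigma\neq\sigma'$, then $x'-x\notin Y$.\\
\emph{(iii)} For every choice of elements $\sigma_E\in\Sigma$, one for each $E\in\mathcal{F}$,
\[ \Big|V\setminus\bigcup_{E\in\mathcal{F}}E(\sigma_E)\Big|\;\leq\;\exp(q^{11}).\]
\end{propositionenv}
Put $\Gamma=\F_q^{10}$. We start from a sum-free set whose Cayley graph has no large independent set. Sets of this kind are well known (see, for example, Alon \cite{Alon}), and a crude random construction will do.
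\begin{lemmaenv}\label{pseudo}
There is a sum-free set $A\subseteq\Gamma$ such that every $I\subseteq\Gamma$ with $(I-I)\cap A=\emptyset$ has $|I|\leq|\Gamma|/(2q)$.
\end{lemmaenv}
\pf Let $r=q^3$, choose $\alpha_1,\dots,\alpha_r\in\Gamma$ uniformly and independently, and let $A$ be the set of these elements. Each equation $\alpha_i+\alpha_j=\alpha_l$ holds with probability $1/|\Gamma|$, whether or not the indices are distinct. Hence $A$ fails to be sum-free with probability at most $r^3/|\Gamma|=1/q$. For a nonzero character $\gamma$ the variables $\cos 2\pi\gamma(\alpha_j)$ have mean zero, so
\begin{equation}\label{cos}
\frac1r\sum_{j=1}^r\cos 2\pi\gamma(\alpha_j)\;\geq\;-\frac{1}{2q}
\end{equation}
except with probability at most $e^{-q/8}$. Since $1/q+q^{10}e^{-q/8}<1$, we may fix a choice for which $A$ is sum-free and \eqref{cos} holds for all $\gamma\neq0$.

Suppose that $(I-I)\cap A=\emptyset$ and $|I|=\delta|\Gamma|$, and write $\hat I(\gamma)=|\Gamma|^{-1}\sum_{x\in I}e^{2\pi i\gamma(x)}$. By Fourier inversion and Parseval's identity,
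\begin{eqnarray*}
0\;=\;\frac1r\sum_{j=1}^r\frac{|I\cap(I+\alpha_j)|}{|\Gamma|}&=&\sum_\gamma|\hat I(\gamma)|^2\,\frac1r\sum_{j=1}^r\cos2\pi\gamma(\alpha_j)\\
&\geq&\delta^2-\frac{\delta}{2q}.
\end{eqnarray*}
Thus $\delta\leq1/(2q)$.\done
\noindent Fix such an $A$, noting that $0\notin A$, and call $I\subseteq\Gamma$ \textit{independent} if $(I-I)\cap A=\emptyset$. Set $\omega=q^{|\Gamma|}$. The next lemma is proved by the argument of Zyablov and Pinsker \cite{ZP} for list decoding of random linear codes.
\begin{lemmaenv}\label{code}
There are linear maps $\lambda_1,\dots,\lambda_a:V\rightarrow\Gamma$ such that, for any independent sets $I_1,\dots,I_a$, at most $\omega$ vectors $x\in V$ satisfy $\lambda_j(x)\in I_j$ for all $j$.
\end{lemmaenv}
\pf Choose the $\lambda_j$ uniformly and independently among the $\F_q$-linear maps, and put $r=|\Gamma|+1$. A set of more than $\omega$ vectors contains $r$ linearly independent ones, say $x_1,\dots,x_r$. For any fixed such vectors the $ar$ images $\lambda_j(x_l)$ are uniform and mutually independent. By Lemma \ref{pseudo}, for fixed $I_1,\dots,I_a$ the probability that $\lambda_j(x_l)\in I_j$ for all $j$ and $l$ is at most $(2q)^{-ar}$. There are at most $q^{ar}$ choices of the vectors and $2^{a|\Gamma|}$ choices of the sets. The lemma therefore fails with probability at most
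\[ q^{ar}\,2^{a|\Gamma|}\,(2q)^{-ar}\;=\;2^{-a},\]
which is less than $1$.\done
\noindent Fix these maps, and define
\begin{equation}\label{Y}
Y\;=\;\{x\in V\;:\;\lambda_j(x)\notin A\cup(-A)\mbox{ for all }j\in[a]\}.
\end{equation}
A \textit{switch} is a triple $(j,\beta_0,\beta_1)\in[a]\times\Gamma\times\Gamma$ with $\beta_1-\beta_0\in A$. Its \textit{sides}, numbered $0$ and $1$, are the disjoint sets $\lambda_j^{-1}(\beta_0)$ and $\lambda_j^{-1}(\beta_1)$. There are at most $a|\Gamma|^2=q^{33}$ switches.

We say that $\Lambda\subseteq V$ \textit{shatters} a set $T$ of switches if, whenever one side of each switch in $T$ is selected, some element of $\Lambda$ lies in all the selected sides. Let $\sh(\Lambda)$ be the number of sets of switches that $\Lambda$ shatters. The following variant of the Sauer--Shelah lemma is proved by a splitting argument modelled on that of Mendelson and Vershynin \cite{MV}.
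\begin{lemmaenv}\label{shatter}
Let $B=2a|\Gamma|$ and let $t\geq0$ be an integer. If $\Lambda\subseteq V$ and $|\Lambda|>\omega B^t$, then $\sh(\Lambda)\geq2^t$.
\end{lemmaenv}
\pf We use induction on $t$. A nonempty set shatters $\emptyset$, which deals with $t=0$. Suppose that $t\geq1$, and let
\[ I_j\;=\;\{\beta\in\Gamma\;:\;|\Lambda\cap\lambda_j^{-1}(\beta)|\geq|\Lambda|/B\}.\]
At most $a|\Gamma||\Lambda|/B=|\Lambda|/2$ elements $x\in\Lambda$ have $\lambda_j(x)\notin I_j$ for some $j$. The others number at least $|\Lambda|/2>\omega$, so by Lemma \ref{code} some $I_j$ is not independent. Hence there is a switch $\tau$ whose sides meet $\Lambda$ in sets $\Lambda_0$ and $\Lambda_1$, each of size at least $|\Lambda|/B>\omega B^{t-1}$.

A set $T$ shattered by $\Lambda_0$ or by $\Lambda_1$ is shattered by $\Lambda$, and does not contain $\tau$. If $T$ is shattered by both, then $\Lambda$ shatters $T\cup\{\tau\}$ as well. It follows that $\sh(\Lambda)\geq\sh(\Lambda_0)+\sh(\Lambda_1)\geq2^t$.\done
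\noindent\textbf{Proof of Proposition \ref{frames}.} Take $Y$ as in \eqref{Y}. For each set of exactly $2h$ switches, list its members in some order as $\tau_1,\dots,\tau_{2h}$, and define a frame $E$ by
\[ E(\sigma)\;=\;\bigcap_{l=1}^{2h}\,(\mbox{side }\sigma_l\mbox{ of }\tau_l).\]
Let $\mathcal{F}$ consist of these frames, so that $|\mathcal{F}|\leq q^{66h}$.\\
(i) The complement of $Y$ is the union of the sum-free sets $\lambda_j^{-1}(A)$ and $\lambda_j^{-1}(-A)$.\\
(ii) The vectors $x$ and $x'$ lie on opposite sides of some switch $(j,\beta_0,\beta_1)$, and so $\lambda_j(x'-x)=\pm(\beta_1-\beta_0)\in A\cup(-A)$.\\
(iii) Let $\Lambda$ be the set in question. It misses a cell of every frame, so it shatters no set of $2h$ switches, and hence no larger set. Therefore
\[ \sh(\Lambda)\;\leq\;\sum_{l<2h}q^{33l}\;<\;q^{66h}\;<\;2^{100h^2}.\]
Lemma \ref{shatter} gives $|\Lambda|\leq\omega B^{100h^2}$. The logarithm of this bound is $q^{10}\log q+O(\log^3q)$, which is at most $q^{11}$.\done

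\noindent\textbf{4. Using each colour many times.} We now carry out Part II and prove Proposition \ref{vector}. Let $J$ be the arc $(\frac14,\frac12]$ in $\R/\Z$. It is sum-free, and two of its elements have sum $0$ only if both equal $\frac12$. Our first lemma provides a cover by sum-free sets in which every vector is covered many times.
\begin{lemmaenv}\label{robust}
Let $W$ be a vector space of dimension $\ell\geq1$ over $\F_q$. There is a list of $50\ell h$ characters of $W$ such that every nonzero $w\in W$ is mapped into $J$ by at least $5\ell h$ members of the list.
\end{lemmaenv}
\pf Choose the characters uniformly and independently. The value of each at a given $w\neq0$ is uniform on $\frac1p\Z/\Z$, so it lies in $J$ with probability $(\lfloor p/2\rfloor-\lfloor p/4\rfloor)/p\geq1/5$. By Hoeffding's inequality the conclusion fails for $w$ with probability at most $e^{-\ell h}\leq q^{-\ell}$, and there are only $q^\ell-1$ choices of $w$.\done
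\noindent Let $\xi$ be a character of an $\F_q$-vector space $W$, and let $x=(x_1,\dots,x_h)\in W^h$. The \textit{signature} $\sig_\xi(x)$ records, for each $j$, which of the four arcs $[\frac l4,\frac{l+1}4)$ contains $\xi(x_j)$. This takes two bits for each $j$, and we regard the signature as an element of $\Sigma$. If $x\neq0$ then its \textit{height} is the largest $j$ with $x_j\neq0$, and this $x_j$ is its \textit{leading term}. We say that $x$ is \textit{$\xi$-led} if it is nonzero and $\xi$ maps its leading term into $J$.
\begin{lemmaenv}\label{triple}
Let $\pi:G\rightarrow W^h$ be a linear map of $\F_q$-vector spaces. Suppose that $x+x'=x''$ in $G$, and that $\pi(x),\pi(x'),\pi(x'')$ are all $\xi$-led. Then $x,x',x''$ may be renamed $v,v',w$, in some order, so that $w=v'-v$ and\\
\emph{(i)} $\pi(v)$ and $\pi(v')$ have the same height and the same leading term;\\
\emph{(ii)} $\pi(w)$ has smaller height;\\
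\emph{(iii)} $\sig_\xi(\pi(v))\neq\sig_\xi(\pi(v'))$.
\end{lemmaenv}
\pf The largest of the three heights is attained at least twice, because $x+x'=x''$. It is not attained three times, because $J$ is sum-free. Let $w$ be the vector whose image has smaller height. If $w$ is one of the summands, let $v$ be the other and put $v'=x''$. If $w=x''$ then the leading terms of $\pi(x)$ and $\pi(x')$ sum to zero, so $\xi$ takes the value $\frac12$ on both. This forces $p=2$, and we may take $v=x$ and $v'=x'$. In either case $w=v'-v$, and (i) and (ii) follow.

If $j$ is the height of $\pi(w)$ then $\xi(\pi(v')_j)-\xi(\pi(v)_j)\in J$. These two values are more than $\frac14$ apart in $\R/\Z$, which gives (iii).\done
\noindent We now set up the arrays. Let $M\geq q^{66h}$ be an integer, and let $G$ be the space of arrays $v=(v_{u,g})$ with entries in $V$, having rows $u\in[h]$ and columns $g\in[hM]$. Thus
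\begin{equation}\label{dim} \dim G\;=\;ah^2M.\end{equation}
Column $g$ of $v$ is an element $\col_g(v)$ of $V^h$. We divide each row into $h$ consecutive blocks of $M$ entries, and so regard row $u$ as an element $\row_u(v)$ of $(V^M)^h$.

For a nonzero row $\rho\in(V^M)^h$, let $z(\rho)\in V^M$ be its leading term, that is, its last nonzero block. Let $b(\rho)\in V$ be its last nonzero entry, and let $g(\rho)\in[hM]$ be the position of that entry. Note that $g(\rho)$ is determined by $z(\rho)$ and the height of $\rho$. A nonzero array has \textit{type} $(u,\rho)$ if its last nonzero row is row $u$, and this row equals $\rho$. Column $g(\rho)$ of such an array has height $u$ and leading term $b(\rho)$.

Let $Y$ and $\mathcal{F}$ be given by Proposition \ref{frames}. An array is \textit{admissible} if it is nonzero and all its entries lie in $Y$.
\para
Apply Lemma \ref{robust} to $V^M$ and to $V$, obtaining characters $\eta_c$ $(c\in[50aMh])$ of $V^M$ and characters $\xi_d$ $(d\in[50ah])$ of $V$. Since $h|\mathcal{F}|\leq hM\leq5aMh$, we may fix for each nonzero $z\in V^M$ an injection
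\[ \iota_z\;:\;[h]\times\mathcal{F}\;\longrightarrow\;\{c\;:\;\eta_c(z)\in J\}.\]
The meaning of $\iota_z(u',E)=c$ is that, when the last nonzero block is $z$, the colour with index $c$ applies the frame $E$ to an entry in row $u'$.

For $u\in[h]$ and $c\in[50aMh]$, the \textit{row colour} $R(u,c)$ is the following set. An array $v$ belongs to it if $v$ is admissible, has type $(u,\rho)$ for some $\rho$, and there are $u'<u$ and $E\in\mathcal{F}$ with
\begin{equation}\label{rowdef}
\iota_{z(\rho)}(u',E)=c\qquad\mbox{and}\qquad v_{u',g(\rho)}\in E\big(\sig_{\eta_c}(\rho)\big).
\end{equation}
\begin{lemmaenv}\label{rowfree}
Each $R(u,c)$ is sum-free.
\end{lemmaenv}
\pf Suppose not. Row $u$ of each member of $R(u,c)$ is $\eta_c$-led, so Lemma \ref{triple} applies with $W=V^M$, $\pi=\row_u$ and $\xi=\eta_c$. It gives $v,v',w\in R(u,c)$ with $w=v'-v$. Let $\rho=\row_u(v)$ and $\rho'=\row_u(v')$. By part (i) of that lemma we have $z(\rho)=z(\rho')$ and $g(\rho)=g(\rho')$; call these $z$ and $g$. Since $\iota_z$ is injective, \eqref{rowdef} holds for $v$ and for $v'$ with the same pair $(u',E)$. Thus
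\[ v_{u',g}\in E\big(\sig_{\eta_c}(\rho)\big)\qquad\mbox{and}\qquad v'_{u',g}\in E\big(\sig_{\eta_c}(\rho')\big).\]
The two signatures differ, by Lemma \ref{triple}(iii). Proposition \ref{frames}(ii) now shows that $w_{u',g}\notin Y$, contradicting the admissibility of $w$.\done
\noindent The arrays which escape the row colours are severely restricted.
\begin{lemmaenv}\label{list}
For each type $(u,\rho)$ there is a set $\mathcal{L}(u,\rho)\subseteq V^h$, of size at most $\exp(hq^{11})$, with the following property. If $v$ is an admissible array of type $(u,\rho)$ which lies in no row colour, then $\col_{g(\rho)}(v)\in\mathcal{L}(u,\rho)$.
\end{lemmaenv}
\pf Fix $u'<u$. For each $E\in\mathcal{F}$ put $\sigma_E=\sig_{\eta_c}(\rho)$, where $c=\iota_{z(\rho)}(u',E)$. These signatures depend only on $\rho$, $u'$ and $E$. As $v$ lies in no row colour, its entry $v_{u',g(\rho)}$ lies outside $\bigcup_E E(\sigma_E)$. By Proposition \ref{frames}(iii), it is confined to a set of size at most $\exp(q^{11})$ which depends only on $\rho$ and $u'$. This holds for each $u'<u$. The entry of the column in row $u$ is $b(\rho)$, and all later entries are zero.\done
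\begin{lemmaenv}\label{guess}
For each type $(u,\rho)$ there are signatures $\sigma(u,\rho,d)\in\Sigma$, for $d\in[50ah]$, such that every $y\in\mathcal{L}(u,\rho)$ satisfies $\sig_{\xi_d}(y)=\sigma(u,\rho,d)$ for some $d$ with $\xi_d(b(\rho))\in J$.
\end{lemmaenv}
\pf Choose the signatures uniformly and independently. At least $5ah$ indices $d$ have $\xi_d(b(\rho))\in J$, so the conclusion fails for a given $y$ with probability at most
\[ (1-|\Sigma|^{-1})^{5ah}\;\leq\;\exp(-5ah/q^2)\;=\;\exp(-5hq^{11}).\]
By Lemma \ref{list}, the sum of these probabilities over $y$ is less than $1$.\done
\noindent Fix these signatures. For $g\in[hM]$ and $d\in[50ah]$, the \textit{column colour} $C(g,d)$ consists of the admissible arrays $v$ whose type $(u,\rho)$ satisfies
\begin{equation}\label{coldef}
g(\rho)=g,\qquad\xi_d(b(\rho))\in J\qquad\mbox{and}\qquad\sig_{\xi_d}(\col_g(v))=\sigma(u,\rho,d).
\end{equation}
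\begin{lemmaenv}\label{colfree}
Each $C(g,d)$ is sum-free.
\end{lemmaenv}
\pf Suppose not. Column $g$ of each member of $C(g,d)$ is $\xi_d$-led, and its height is the index of the last nonzero row of the whole array. Apply Lemma \ref{triple} with $W=V$, $\pi=\col_g$ and $\xi=\xi_d$. It gives $v,v',w\in C(g,d)$ with $w=v'-v$, such that the last nonzero rows of $v$ and $v'$ have the same index $u$, while that of $w$ has smaller index. In particular $\row_u(w)=0$, so $v$ and $v'$ have the same type. By \eqref{coldef}, $\col_g(v)$ and $\col_g(v')$ have the same signature. This contradicts Lemma \ref{triple}(iii).\done
\noindent\textbf{Proof of Proposition \ref{vector}.} An array has $h^2M$ entries, so by Proposition \ref{frames}(i) the arrays with some entry outside $Y$ are covered by $2ah^2M$ sum-free sets. Every other nonzero array is admissible, and by Lemmas \ref{list} and \ref{guess} it lies in a row colour or a column colour. There are $50ah^2M$ colours of each kind, and they are sum-free by Lemmas \ref{rowfree} and \ref{colfree}. In view of \eqref{dim}, we have shown that
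\[ s(G)\;\leq\;102\dim G.\]
Now suppose that $n\geq\exp(70\log^2q)$. As $q$ is large, this implies that $n\geq ah^2q^{66h}$. We may therefore take $M=\lceil n/(ah^2)\rceil$, and then $n\leq\dim G\leq2n$. Restricting the cover to a subspace of dimension $n$ completes the proof.\done

\noindent\textbf{5. From vector spaces to the integers.} Write $\|\theta\|$ for the distance from a real number $\theta$ to $\Z$, and $\langle\theta\rangle$ for the nearest integer when $\|\theta\|<\frac13$. We use the following standard observation:
\begin{equation}\label{round}
\mbox{if }\ \|\theta\|,\ \|\theta'\|,\ \|\theta+\theta'\|<\tfrac13\quad\mbox{then}\quad\langle\theta\rangle+\langle\theta'\rangle=\langle\theta+\theta'\rangle.
\end{equation}
Indeed the two sides are integers which differ by less than $1$. The excluded values are cheap to cover. In $\R/\Z$ the open arc $(\frac13,\frac23)$ is sum-free, and the closed arc is the union of the two sum-free sets $[\frac13,\frac23)$ and $\{\frac23\}$.
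\para
\textbf{Proof of Theorem \ref{main}.} Put $n=\lfloor k/205\rfloor$ and $P=\exp\sqrt{(\log n)/70}$. By Bertrand's postulate there is a prime $p$ with $P/2\leq p\leq P$. For large $k$, Proposition \ref{vector} covers $\F_p^n\setminus\{0\}$ by $204n$ sum-free sets.

The integers $x$ with $\|x/p^j\|>\frac13$ for some $j\in\{0,\dots,n-1\}$ are covered by $n$ sum-free sets. Let $X$ be the set of all other integers. Since $p>3$, every $x\in X$ has $\|x/p^j\|<\frac13$ for each such $j$, and we may define $\phi:X\rightarrow\F_p^n$ by
\[ \phi(x)\;=\;\big(\langle x\rangle,\langle x/p\rangle,\dots,\langle x/p^{n-1}\rangle\big)\pmod p.\]
By \eqref{round}, $\phi(x+y)=\phi(x)+\phi(y)$ whenever $x,y,x+y\in X$. Hence the preimage under $\phi$ of a sum-free set is sum-free. If $x\in X$ is not divisible by $p^n$ then $x=p^jx'$ with $j<n$ and $p\nmid x'$. In this case $\langle x/p^j\rangle=x'$, and so $\phi(x)\neq0$.

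The integers not divisible by $m=p^n$ are therefore covered by $205n\leq k$ sum-free sets, and in particular $S(k)\geq m-1$. Finally,
\[ \log m\;=\;(1+o(1))\,\frac{k\sqrt{\log k}}{205\sqrt{70}},\]
and $205\sqrt{70}<2000$.\done
\noindent\textbf{Proof of Theorem \ref{groups}.} We may assume that $N$ is large, since $s(G)<N$ always. For any subgroup $H$ of $G$ we have
\begin{equation}\label{ext} s(G)\;\leq\;s(H)+s(G/H),\end{equation}
as one sees by pulling back a cover of $G/H$. Put $t=\frac1{30}\sqrt{\log\log N}$. Decompose $G$ into cyclic groups of prime power order. Let $G_1$ be the sum of those of order greater than $e^t$, and $G_2$ the sum of the rest. By \eqref{ext} it is enough to show that $s(G_1)$ and $s(G_2)$ are both $O(t^{-1}\log N)$.

Write $G_1=\bigoplus_{i=1}^r\Z/m_i\Z$, so that $r\leq t^{-1}\log N$. The elements $x$ with $\|x_i/m_i\|\geq\frac13$ for some $i$ are covered by $2r$ sum-free sets. Represent each remaining element by integers $x_i$ with $|x_i|<m_i/3$, and put
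\[ \psi(x)\;=\;\sum_{i=1}^r x_i\,m_1\cdots m_{i-1}.\]
A relation $x+y=z$ between such elements holds coordinatewise in $\Z$, because $|x_i+y_i-z_i|<m_i$. It therefore implies that $\psi(x)+\psi(y)=\psi(z)$. We have $|\psi(x)|<N$, and by considering the first nonzero coordinate we see that $\psi(x)\neq0$ when $x\neq0$. By Theorem \ref{main}, each of $[N]$ and $-[N]$ is a union of $O(t^{-1}\log N)$ sum-free sets. Their preimages under $\psi$ complete the cover of $G_1\setminus\{0\}$.

Next consider a group $H=\F_p^d$ with $p\leq e^t$ prime. Choose a power $q$ of $p$ with $e^t\leq q\leq e^{2t}$. Then $\exp(70\log^2q)\leq(\log N)^{1/3}$, and $H$ embeds in $\F_q^n$ as soon as $n\geq t^{-1}\log|H|$. Proposition \ref{vector} gives
\[ s(H)\;\leq\;204\big(t^{-1}\log|H|+(\log N)^{1/3}+1\big).\]
Filtering each $p$-primary component $K$ of $G_2$ by the subgroups $p^jK$, we obtain a series for $G_2$ whose factors are groups of this kind, at most one for each prime power not exceeding $e^t$. The orders of the factors have product $|G_2|$. By \eqref{ext},
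\[ s(G_2)\;=\;O\big(t^{-1}\log N+e^t(\log N)^{1/3}\big)\;=\;O(t^{-1}\log N),\]
as required.\done
\noindent\textbf{Proof of Corollary \ref{sets}.} Let $X$ be the given set, and put $m=4N$. For each $x\in X$, the set of $\theta\in[0,1]$ with $\|\theta x\|<1/m$ has measure $1/(2N)$. We may therefore fix $\theta$ such that $m\theta x$ is at distance at least $1$ from $m\Z$ for every $x\in X$. Two sum-free sets cover the $x\in X$ with $\|m\theta x\|\geq\frac13$. On the rest of $X$, the map $x\mapsto\langle m\theta x\rangle\pmod m$ takes only nonzero values, and by \eqref{round} it preserves solutions of $x+y=z$. Thus $X$ is a union of $s(\Z/m\Z)+2$ sum-free sets, and Theorem \ref{groups} applies.\done

\noindent\textbf{Concluding remarks.} We have not determined the order of $\log S(k)$, which now lies between constant multiples of $k\sqrt{\log k}$ and $k\log k$. The square root has a single source. A frame is made from about $\log q$ switches, each of which can be chosen in $q^{O(1)}$ ways, and we need at least as many colours as frames. A version of Proposition \ref{frames} with only $q^{O(1)}$ frames would give $S(k)\geq k^{ck}$, but the construction in \S 3 does not provide one. The numerical constants have not been optimised.

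\end{document}
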